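# Recurrence of the frog model on arbitrary graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the frog model with $6\deg(x)$ sleeping frogs at each vertex $x$, either exactly or as a Poisson mean, is recurrent on every infinite connected locally finite graph. We also prove that a vertex-transitive graph is amenable if and only if the Poisson frog model on it is recurrent at every positive density. Finally, we prove Benjamini's conjecture that on finite graphs of bounded degree, at any fixed density, frogs with polylogarithmic lifetime visit every vertex with high probability.

## 1. Introduction

All graphs $G=(V,E)$ are simple, connected and locally finite. Place independent numbers $\eta_x$ of sleeping frogs at the vertices, and one extra awake frog at a root $o$. Awake frogs perform independent simple random walks and wake the frogs at every vertex they visit. The model is *recurrent* if almost surely infinitely many frogs visit $o$, and *transient* if almost surely finitely many do. "Density $\lambda$" means that the $\eta_x$ are i.i.d. Poisson$(\lambda)$.

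The basic question is how many frogs are needed for recurrence when a single walk is transient.

### Previous results

Rosenberg [18] gave sharp criteria for frogs with drift on the line. For simple random walk on $\mathbb Z^d$, every positive density is recurrent (Telcs and Wormald [19], Popov [17]). On the $d$-ary tree there is a phase transition (Hoffman, Johnson and Junge [8]) at a density of order $d$ (Johnson and Junge [9]). Michelen and Rosenberg found recurrent phases on Galton–Watson trees [15] and on all nonamenable trees of bounded degree [14]. These recurrence proofs rely on lattice or tree geometry. Three general problems were left open.

1. Hermon [6, Conjecture 1.3] conjectured a transition from transience to recurrence on every nonamenable graph of bounded degree. Transience at low density is standard, and without transitivity an intermediate phase can occur [14]. What remained was the existence of a recurrent phase.

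2. Angel, de la Riva, Hermon and Shi [2, §1.1] asked whether, on every amenable transitive graph and at every density, all vertices are visited. An analogue for the social network model was proved in [7].

3. Benjamini conjectured that on finite graphs of bounded degree, a polylogarithmic lifetime suffices for the frogs to visit every vertex [6, Conjecture 1.1]. This was known for $d$-ary trees [6], and for tori and regular expanders [3].

Mönch and Klippel [16] have announced a manuscript in preparation on immortal frogs and lifespan bounds. I do not know its contents.

### New results

We solve all three problems.

**Theorem 1.** *Let $G$ be any infinite graph. Suppose that each $\eta_x$ is Poisson with mean at least $6\deg(x)$, or that each $\eta_x$ is deterministic and at least $6\deg(x)$. Then almost surely every vertex is visited, and the model is recurrent.*

No symmetry, expansion or degree bound is assumed. By [9], the linear dependence on the degree is optimal.

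**Theorem 2.** *Let $G$ be infinite, vertex-transitive and amenable. Let the $\eta_x$ be i.i.d. with $\mathbb P(\eta_x\ge1)>0$. Then almost surely every vertex is visited, and the model is recurrent.*

**Corollary 3.** *Let $G$ be infinite and vertex-transitive, with degree $\Delta$ and spectral radius $\rho$. There is a critical density $\lambda_c$ such that the model is transient for $\lambda<\lambda_c$ and recurrent for $\lambda>\lambda_c$. It satisfies*
$$\rho^{-1}-1\le\lambda_c\le6\Delta,$$
*and $\lambda_c=0$ if and only if $G$ is amenable.*

**Theorem 4.** *Fix $\Delta$ and $\lambda>0$. Consider the model at density $\lambda$ on a graph with $n$ vertices and maximum degree at most $\Delta$. Let each frog die $\lceil(\log n)^{22}\rceil$ steps after waking. Then, for every $a>0$, all vertices are visited with probability $1-o(n^{-a})$, uniformly in the graph and the root.*

The exponent $22$ is not optimized. The expected optimal exponent is $2$ [6].

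Theorem 1 is proved by an adaptive Peierls argument, in which time-reversed frog paths locate the boundary of the visited set. Random walks were used to control Peierls sums, in a different way, by Easo, Severo and Tassion [5]. For Theorems 2 and 4, we watch the frogs only on a sparse set of sites that release many frogs. This reduces the model to undirected independent percolation.

### Notation

Write $P_x$ and $E_x$ for simple random walk $(X_t)$ started at $x$, and $p_t$ for its transition probabilities. Let $T_A$ and $T_A^+$ be the first times $t\ge0$ and $t\ge1$ at which a path is in $A$. Put
$$\nu=\sum_x\deg(x)P_x .$$
For $t\ge1$, the paths beginning with $(x_0,\dots,x_t)$ have $\nu$-measure $\prod_{0<i<t}\deg(x_i)^{-1}$. This is unchanged when the segment is reversed, a fact we call *reversal*.

We sample the paths of all frogs in advance. A set $D\subseteq V$ is *closed* if the path of every sleeping frog that starts in $D$ stays in $D$. The visited set is the smallest closed set containing the range of the initial frog.

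## 2. Proof of Theorem 1

With Poisson$(6\deg x)$ frogs at each $x$, the paths of the sleeping frogs form a Poisson process $\Pi$ of intensity $6\nu$. We prove the following stronger statement.

**Proposition 5.** *Almost surely, $V$ is the only closed set that contains an infinite connected set.*

A *state* is a pair $\sigma=(W,S)$ of disjoint finite sets of vertices. One should think of $W$ as known to lie inside a closed set, and of $S$ as known to lie outside it.

A path is a *violator* of $\sigma$ if $T_W<T_S<\infty$. Its *delay* is $T_W$. Let $\mathcal V_L(\sigma)$ be the set of violators with delay less than $L$.

### 2.1. There are many violators

**Lemma 6.** *Let $S$ be finite. Let $w$ lie in an infinite component $U$ of $G\setminus S$ and be adjacent to $s\in S$. Then the paths that first enter $S$ by the step $w\to s$ have infinite $\nu$-measure.*

*Proof.* Consider any edge from $w'\in U$ to $s'\in S$. By reversal, the paths that first enter $S$ along this edge at time $t+1$ have measure $P_{w'}(T_S>t)$. Summing over $t$ gives $E_{w'}T_S$.

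Suppose that $E_wT_S<\infty$. Since $U$ is connected, $E_zT_S<\infty$ for every $z\in U$. Then almost every path starting in $U$ enters $S$ along one of finitely many edges, and each of these edges accounts for finite measure. But the paths starting in $U$ have measure $\sum_{z\in U}\deg z=\infty$. ∎

A *branch* of $(W,S)$ is a simple path of positive length with one endpoint in $S$ and all other vertices in $W$. The next lemma is the key estimate.

**Lemma 7.** *If $\sigma$ has edge-disjoint branches of lengths $r_1,\dots,r_k\le L$, where $L$ is a positive integer, then*
$$\nu(\mathcal V_L(\sigma))\ge\frac12\sum_{i=1}^k\sqrt{r_i}.$$

*Proof.* If $L=1$, the branches are $k$ distinct edges from $W$ to $S$. The paths that begin with any one of them have measure $1$, which proves the claim.

Now let $L\ge2$. Put $F=W\cup S$, $\beta=1-1/L$ and $h(x)=E_x\beta^{T_S}$, with $\beta^\infty=0$. Reversal and the Markov property at $T_F$ give
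$$\nu(\mathcal V_L(\sigma))=\sum_{w\in W}\deg(w)\,P_w(T_S<\infty)\sum_{t<L}P_w(T_F^+>t).$$
Since $\sum_{t\ge0}\beta^t=L$, every nonincreasing nonnegative sequence $(a_t)$ satisfies $\sum_{t<L}a_t\ge\sum_{t\ge0}\beta^ta_t$. Also $P_w(T_S<\infty)\ge h(w)$. Therefore
$$\nu(\mathcal V_L(\sigma))\ge L\sum_{w\in W}e(w)h(w),\qquad e(w):=\deg(w)\bigl(1-E_w\beta^{T_F^+}\bigr)\ge\frac{\deg w}{L}.\tag{1}$$

For $x,y\in F$, let
$$c(x,y)=\deg(x)\,E_x\bigl[\beta^{T_F^+};\,X_{T_F^+}=y\bigr].$$
This is symmetric by reversal, and it is at least $\beta$ when $x\sim y$. For $w\in W$ we have
$$\deg(w)h(w)=\sum_yc(w,y)h(y),\qquad \deg(w)=e(w)+\sum_yc(w,y).$$
Hence $e(w)h(w)=\sum_yc(w,y)(h(y)-h(w))$.

Multiply by $1-h(w)$ and sum over $W$. Since $1-h$ vanishes on $S$, symmetry of $c$ gives
$$\sum_{w\in W}e(w)h(w)(1-h(w))=\sum_{\{x,y\}\subseteq F}c(x,y)(h(x)-h(y))^2.$$
Combining this with (1), we obtain
$$\nu(\mathcal V_L(\sigma))\ge\sum_{w\in W}\deg(w)h(w)^2+(L-1)\sum_{\{x,y\}\subseteq F,\ x\sim y}(h(x)-h(y))^2.\tag{2}$$

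Let $f_0=1,f_1,\dots,f_r$ be the values of $h$ along a branch of length $r$. Because the branches are edge-disjoint, the right side of (2) is at least the sum over branches of
$$\mathcal E=(L-1)\sum_{j=1}^r(f_j-f_{j-1})^2+2\sum_{j=1}^{r-1}f_j^2+f_r^2 .$$
It remains to check that $\mathcal E\ge\sqrt r/2$.

- If $r=1$, then $\mathcal E\ge(1-f_1)^2+f_1^2\ge\frac12$.
- If $r=2$, minimizing over $f_2$ gives $\mathcal E\ge(1-f_1)^2+\frac52f_1^2\ge\frac57>\frac{\sqrt2}2$.
- If $r\ge3$, put $m=\lfloor\sqrt r\rfloor<r$, and let $j\in\{1,\dots,m\}$ minimize $f_j^2$. By Cauchy–Schwarz,
$$\mathcal E\ge\frac{r-1}m(1-f_j)^2+2mf_j^2\ge\Bigl(\frac m{r-1}+\frac1{2m}\Bigr)^{-1}.$$
This equals $1$ for $r=3$ and $12/11$ for $r=4$. For $r\ge5$, the two terms in the bracket are at most $5/(4\sqrt r)$ and $3/(4\sqrt r)$. ∎

### 2.2. The exploration

The *stem* of a violator $\gamma$ is $(\gamma_0,\dots,\gamma_{T_W})$. Fix an enumeration of all finite paths.

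Given a state $(W,S)$, select the shortest stem of a violator in $\Pi$, breaking ties by the enumeration. Reverse this stem and erase its loops. The result is a simple path $z_0,\dots,z_m$ with
$$z_0\in W,\qquad z_1,\dots,z_m\notin W\cup S,\qquad z_m=\gamma_0,$$
and $m$ is at most the delay.

For $1\le r\le m$, the *$r$-move* replaces the state by
$$\bigl(W\cup\{z_1,\dots,z_{r-1}\},\ S\cup\{z_r\}\bigr).$$
The move is undefined if $r>m$ or if $\Pi$ contains no violator.

An $r$-move creates a branch of length $r$. Every edge of this branch contains a newly added vertex, so successive moves create edge-disjoint branches.

For a deterministic state $\sigma$ and positive integers $r_1,\dots,r_k$, let $\mathcal A(\sigma;r_1,\dots,r_k)$ be the event that both of the following hold:

- the moves $r_1,\dots,r_k$ can be made in succession from $\sigma$;
- the final state has no violator in $\Pi$ with delay less than $\max_ir_i$.

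**Lemma 8.** *Almost surely, for every state $\sigma$, only finitely many of the events $\mathcal A(\sigma;r_1,\dots,r_k)$ occur.*

*Proof.* Colour each frog red with probability $1/3$ and blue otherwise. The red and blue processes are independent, and the blue one has intensity $4\nu$.

On $\mathcal A=\mathcal A(\sigma;r_1,\dots,r_k)$, choose for each move one violating frog with the selected stem, without looking at the colours. Given $\Pi$, these frogs are all red with probability at least $3^{-k}$. In that case the red process alone selects the same stems and reaches the same final state $\sigma'$. Moreover, no blue frog lies in $\mathcal V_L(\sigma')$, where $L=\max_ir_i$.

Conditioning on the red process and applying Lemma 7 gives
$$3^{-k}\,\mathbb P(\mathcal A)\le\exp\Bigl(-2\sum_i\sqrt{r_i}\Bigr).$$
Now
$$\sum_{r\ge1}e^{-2\sqrt r}\le e^{-2}+e^{-2\sqrt2}+\int_2^\infty e^{-2\sqrt x}\,dx=e^{-2}+\bigl(\tfrac32+\sqrt2\bigr)e^{-2\sqrt2}<0.31 .$$
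So the sum of $\mathbb P(\mathcal A)$ over all $k$ and $r_1,\dots,r_k$ is at most $\sum_k0.93^k<\infty$. Apply the Borel–Cantelli lemma to each of the countably many states. ∎

*Proof of Proposition 5.* Almost surely the conclusion of Lemma 8 holds, and $\Pi$ contains a violator of every state whose violators have infinite $\nu$-measure. Fix such a $\Pi$.

Suppose that $D\ne V$ is closed and has an infinite component. Choose $w$ in that component adjacent to some $s\notin D$, and put $\sigma_0=(\{w\},\{s\})$. We make infinitely many moves from $\sigma_0$, maintaining
$$W\subseteq D,\qquad S\cap D=\varnothing.\tag{3}$$

Suppose that $\sigma_{i-1}$ satisfies (3). Then $w$ lies in an infinite component of $G\setminus S$, so by Lemma 6 there is a violator in $\Pi$. Let $\ell_i$ be the least delay of such a violator, and let $z_0,\dots,z_m$ be the selected simple path.

The selected violator visits $S$, and $D$ is closed, so its starting point $z_m$ is not in $D$. On the other hand $z_0\in D$. Let $r_i$ be the first index with $z_{r_i}\notin D$, and make the $r_i$-move. The new state $\sigma_i$ satisfies (3), and $1\le r_i\le\ell_i$.

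There is an index $j$ such that
$$\ell_{k+1}\ge\max(\ell_{j+1},\dots,\ell_k)\quad\text{for infinitely many }k>j.$$
Indeed, if $(\ell_i)$ is unbounded, take $j=0$. Otherwise take $j$ so large that no later term exceeds $\limsup\ell_i$.

For each such $k$, the state $\sigma_k$ has no violator in $\Pi$ with delay less than $\max(r_{j+1},\dots,r_k)$. Thus $\mathcal A(\sigma_j;r_{j+1},\dots,r_k)$ occurs for infinitely many $k$, contradicting Lemma 8. ∎

### 2.3. Conclusion

The visited set is closed and contains the range of the initial frog, which is infinite and connected. By Proposition 5 and monotonicity, every vertex is visited in the Poisson case.

For deterministic counts we use the comparison argument of Johnson and Junge [10]. Fix $y$, and keep only the sleeping frogs in a finite set $F$. A shortest chain of activations reaching $y$ uses at most one sleeping frog from each vertex. So, given everything except the sleeping frogs at $x\in F$, the probability that $y$ is not visited is either $0$ or $\mathbb E u^{\eta_x}$. Here $u\in[0,1]$ does not depend on the law of $\eta_x$.

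Since $u^j\le e^{-j(1-u)}$, replacing Poisson$(j)$ by the constant $j$ does not increase this probability. Make the replacement at each vertex of $F$ in turn, and then let $F\uparrow V$.

Finally, Lemma 6 with $S=\{o\}$ gives
$$\sum_x\deg(x)P_x(T_o<\infty)=\infty.\tag{4}$$
By independence, almost surely infinitely many frogs have paths that hit $o$. All of them are woken. This proves Theorem 1. ∎

## 3. From arrows to undirected percolation

We use a form of the classical exploration coupling between directed and undirected percolation; see McDiarmid [13].

Let $\omega$ be a countable set and $J$ a symmetric nonnegative function on $\omega\times\omega$. The *random graph with intensity $J$* contains each pair $\{x,y\}$ of distinct points independently with probability $1-e^{-J(x,y)}$.

**Lemma 9.** *Let $K$ be a stochastic matrix on $\omega$. Let each $x\in\omega$ send $N$ arrows to targets with law $K(x,\cdot)$, all independently. For $Z\subseteq\omega$, let $\operatorname{In}(Z)$ consist of $Z$ and all points from which a directed path of arrows leads to $Z$. Let $H$ be the random graph with a symmetric intensity $J\le NK$. Then $\operatorname{In}(Z)$ stochastically dominates the union of the clusters of $H$ that meet $Z$.*

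*Proof.* Start with $I=Z$, and run through a list in which every ordered pair appears infinitely often. On reaching an untested pair $(x,y)$ with $x\notin I$ and $y\in I$, test whether $x$ has an arrow to $y$. If it does, add $x$ to $I$.

All earlier tests of the arrows of $x$ were negative. So the conditional probability of success is at least
$$1-(1-K(x,y))^N\ge1-e^{-J(x,y)}.$$
Each unordered pair is tested at most once. We can therefore couple the tests with $H$ so that a test succeeds whenever its pair is an edge of $H$. The limiting set $I$ is contained in $\operatorname{In}(Z)$, and no edge of $H$ leaves it. ∎

In both applications, $\omega$ is a random set of *hubs*. Visiting a hub releases $N+1$ independent walks from it. Of these, $N$ determine the arrows, and the last is called the *scout*.

## 4. Amenable graphs

We prove Theorem 2. By (4), applied to the first frog at each occupied vertex, it suffices to show that every vertex is visited. If simple random walk is recurrent, the initial frog does this. So assume that it is transient.

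"Invariant" refers to $\operatorname{Aut}(G)$. Amenable transitive graphs are unimodular, so the mass-transport principle holds [12, Chapter 8]:
$$\sum_y\Phi(o,y)=\sum_y\Phi(y,o)\quad\text{for every diagonally invariant }\Phi\ge0.$$

**Lemma 10.** *Let $Y\subseteq V$ be an invariant, almost surely nonempty random set. Then almost surely an independent walk from any vertex visits infinitely many vertices of $Y$.*

*Proof.* The function $u(x)=P_x(T_Y=\infty)$ is at most its average over the neighbours of $x$. By invariance both sides have the same expectation, so $u$ is almost surely harmonic. It is nonnegative and vanishes on $Y$, so it vanishes everywhere. The Markov property gives infinitely many visits to $Y$, and transience gives infinitely many distinct vertices. ∎

### Step 1: Hubs

Put $\varepsilon_j=1/(8(j+1)^2)$ for $j\ge0$, so that $\sum_j\varepsilon_j<1/4$. Fix an integer $N$ with
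$$\sum_{j\ge0}\exp(-N\varepsilon_j^22^j)\le\tfrac14.$$

Let $\Theta(x)$ be the set of vertices whose distance from $x$ is even and at most $2N$. It contains $x$ and has at least $N+1$ elements. Choose an even $n_0$ such that some closed walk of length $n_0$ from $x$ covers $\Theta(x)$.

Call $x$ a *hub* if both of the following hold:

- every $z\in\Theta(x)$ has a sleeping frog, and the first such frog is at $x$ after $n_0$ steps;
- the first sleeping frog of $x$ covers $\Theta(x)$ in its first $n_0$ steps.

The set $\omega$ of hubs is invariant and finitely dependent, and it has positive density. It is therefore almost surely nonempty.

Visiting a hub $x$ wakes the first frogs of all vertices of $\Theta(x)$. No frog serves two hubs, because its position at step $n_0$ identifies its hub. Given $\omega$, the paths of these frogs after step $n_0$ are independent walks started at their hubs. So each hub releases $N+1$ independent walks.

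Let $Q(x,y)=P_x(X_{T_\omega^+}=y)$ for $x,y\in\omega$. This matrix is stochastic by Lemma 10, irreducible, and symmetric by reversal. By transience, $Q^t(x,y)\to0$ as $t\to\infty$.

For deterministic positive integers $t_j$ chosen below, let
$$K=\frac12\sum_{t\ge1}2^{-t}Q^t+\sum_{j\ge0}\varepsilon_jQ^{2t_j}+\Bigl(\frac12-\sum_j\varepsilon_j\Bigr)\mathrm{Id}.$$
A walk from $x$ yields an arrow with law $K(x,\cdot)$: record its position after an independent random number of returns to $\omega$.

Let $H$ be the random graph on $\omega$ with intensity $NK$.

### Step 2: The $t_j$ can be chosen so that $H$ has an infinite cluster

Build $H$ in layers that are independent given $\omega$. Let $H_0$ have intensity $\frac N2\sum_t2^{-t}Q^t$. Obtain $H_{j+1}$ from $H_j$ by adding a layer with intensity $N\varepsilon_jQ^{2t_j}$.

Write $C_j(x)$ for the cluster of $x$ in $H_j$. Write $\mathbb P^\circ$ and $\mathbb E^\circ$ for conditioning on $o\in\omega$.

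Suppose that $t_0,\dots,t_{j-1}$ have been chosen. If $H_j$ has an infinite cluster with positive probability, choose the remaining times arbitrarily. Otherwise, bounded convergence lets us choose $t=t_j$ with
$$\mathbb E^\circ Q^{2t}(o,C_j(o))\le\varepsilon_j^2.$$

Let $\Lambda$ be the union of the clusters of $H_j$ of size at least $2^j$. For such a cluster $C$, put
$$a(C)=\frac1{|C|}\sum_{x\in C}Q^{2t}(x,\Lambda\setminus C).$$
Let $A$ be the union of those clusters with $a(C)<\varepsilon_j$, and let $q=\mathbb P^\circ(o\in A)$. Mass transport and the symmetry of $Q$ give
$$\mathbb E^\circ Q^t(o,A)=q,\qquad \mathbb E^\circ\bigl[Q^t(o,A)^2\bigr]=\mathbb E^\circ\bigl[1_A(o)Q^{2t}(o,A)\bigr].$$
Mass transport also allows us to average over the finite cluster of $o$. By Jensen's inequality,
$$q^2\le\mathbb E^\circ\bigl[1_A(o)\,a(C_j(o))\bigr]+\varepsilon_j^2\le\varepsilon_jq+\varepsilon_j^2.$$
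Hence $q\le2\varepsilon_j$.

The new layer joins each cluster in $\Lambda\setminus A$ to another cluster in $\Lambda$ with probability at least $1-\exp(-N\varepsilon_j^22^j)$. Therefore
$$\mathbb P^\circ\bigl(|C_{j+1}(o)|\ge2^{j+1}\bigr)\ge\mathbb P^\circ\bigl(|C_j(o)|\ge2^j\bigr)-2\varepsilon_j-\exp(-N\varepsilon_j^22^j).$$
If this construction continues for all $j$, then $\mathbb P^\circ(|C_j(o)|\ge2^j)\ge1/4$ for every $j$. In either case, $H$ has an infinite cluster with positive probability.

### Step 3: The infinite cluster is unique

We follow Burton and Keane [4]. The pair $(\omega,H)$ is an equivariant function of independent variables attached to vertices and pairs of vertices. Since automorphisms can move any finite set off itself, invariant events are trivial. So the number of infinite clusters is almost surely constant.

Given $\omega$, the edges are independent, every pair of hubs is an edge with positive probability, and each degree has mean at most $N$. There cannot be exactly two infinite clusters, since adding an edge would merge them with positive probability.

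Suppose that there are at least three. Add edges $\{x,y\}$ and $\{x,z\}$, where $x,y,z$ lie in different infinite clusters. Then $x$ becomes a *trifurcation*: deleting it splits its cluster into pieces of which at least three are infinite. So $o$ is a trifurcation with some probability $\theta>0$.

For a finite $F\subset V$, take the edges of $H$ inside $F$, and add one pendant leaf for each edge of $H$ leaving $F$. Take a minimal subforest that preserves all connections between these leaves. Every trifurcation in $F$ has degree at least three in this forest. So there are no more trifurcations in $F$ than edges leaving $F$. For every $r$, it follows that
$$\theta|F|\le N\,\bigl|\{x\in F:\operatorname{dist}(x,V\setminus F)\le r\}\bigr|+|F|\;\mathbb E\bigl|\{y:\operatorname{dist}(o,y)>r,\ \{o,y\}\in H\}\bigr|.$$
Divide by $|F|$, let $F$ run through a Følner sequence, and then let $r\to\infty$. This gives $\theta=0$, a contradiction.

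Thus $H$ almost surely has a unique infinite cluster $C_\infty$. It is an invariant random set.

### Step 4: Every vertex is visited

Fix $y$, and let $Z$ be the set of hubs whose scout hits $y$. Given $\omega$, take $H$ independent of the scouts. On a transitive graph $P_x(T_y<\infty)=P_y(T_x<\infty)$, so Lemma 10 gives
$$\sum_{x\in C_\infty}P_x(T_y<\infty)=\infty.$$
The scouts are independent, so $Z$ meets $C_\infty$ almost surely.

Apply Lemma 9 conditionally on $\omega$ and the scouts. It shows that $\operatorname{In}(Z)$ stochastically dominates $C_\infty$. The initial frog is independent of all these objects, and by Lemma 10 it hits $C_\infty$ almost surely. Hence it hits $\operatorname{In}(Z)$ almost surely. A chain of arrows followed by a scout then reaches $y$. This proves Theorem 2. ∎

*Proof of Corollary 3.* Kosygina and Zerner [11, Theorem 1] proved a zero–one law for i.i.d. frog counts and transitive irreducible walks. It states that, starting from the frogs at $o$ and conditioning on there being at least one, infinitely many frogs visit $o$ with probability $0$ or $1$. This applies to our convention, because the laws of $1+\mathrm{Poisson}(\lambda)$ and of $\mathrm{Poisson}(\lambda)$ conditioned to be positive are equivalent.

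Monotonicity in $\lambda$ now gives $\lambda_c$. Theorem 1 gives $\lambda_c\le6\Delta$, and Theorem 2 gives $\lambda_c=0$ for amenable $G$.

For the standard lower bound, dominate the model by a branching random walk in which each particle produces Poisson$(\lambda)$ additional particles at every step. The expected number of particles at $o$ at time $t$ is at most $(1+\lambda)^{t+1}\rho^t$. This is summable when $\lambda<\rho^{-1}-1$. Finally, $\rho<1$ when $G$ is nonamenable [12, Chapter 6]. ∎

## 5. Finite graphs

We prove Theorem 4. Constants depend only on $\Delta$ and $\lambda$, and $n$ is large. A quantity is *negligible* if it is $o(n^{-a})$ for every $a$, uniformly in the graph. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

Put
$$k=\lceil\log n\,\log\log n\rceil,\qquad R=k^3,\qquad m=k^5,\qquad\varepsilon=k^{-17},\qquad\tau=k^{21}.$$
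Then $e^{-ck}$ is negligible for every fixed $c>0$, and $\tau\le(\log n)^{22}$. We show that lifetime $\tau$ suffices.

### Step 1: Random walk estimates

Let $g_t(x,y)=\sum_{s<t}p_s(x,y)$. If $\Delta\sqrt t<n$, then
$$g_t(x,y)\le(\Delta^2+1)\sqrt t.\tag{5}$$
We recall the standard proof (cf. [1, Chapter 6]). Reversibility gives $\sum_zg_t(z,y)\le\Delta t$. So the set $U=\{z:g_t(z,y)>\sqrt t\}$ has at most $\Delta\sqrt t$ elements. The expected number of visits to $y$ before leaving $U$ is at most $\deg(y)$ times the effective resistance from $y$ to $V\setminus U$, hence at most $\Delta|U|$. Later visits contribute at most $\sqrt t$.

By (5), the sum of the squared occupation times of a $t$-step walk has mean $O(t^{3/2})$. By Markov's inequality and Cauchy–Schwarz, the walk visits at least $c\sqrt t$ vertices with probability at least $1/2$. Splitting time into blocks of length $Ck^2$, we see that w.o.p. $X_1,\dots,X_R$ include $k$ distinct vertices.

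Call a random set $Y$ *thick* if $\max_{|U|=k}\mathbb P(Y\cap U=\varnothing)$ is negligible. For a thick set, Fubini's theorem, Markov's inequality and a union bound show that w.o.p.
$$\max_xP_x(T_Y^+>R)\ \text{ is negligible}.\tag{6}$$

### Step 2: Hubs

Let $N=8\Delta$, and let $\omega$ be the set of vertices with at least $N+1$ sleeping frogs. This is an i.i.d. set of some constant density $p>0$, so it is thick.

To define an arrow, follow a walk from a hub. At each visit to $\omega$, including time $0$, stop with probability $\varepsilon$. Let $K(x,y)$ be the probability of stopping at $y$. By reversal,
$$b(x,y)=\deg(x)K(x,y)$$
is symmetric on $\omega$.

Suppose that $\omega$ satisfies (6). Then w.o.p. the walk makes $\tau/R=k/\varepsilon$ visits to $\omega$ before time $\tau$, so w.o.p. it stops before time $\tau$. Together with (5), this gives
$$\max_{x,y}K(x,y)\le C\varepsilon\sqrt\tau=Ck^{-13/2}=o\bigl(1/(km)\bigr).\tag{7}$$

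Given $\omega$, let $H_1$ and $H_2$ be independent random graphs with intensity $4b$. Their union $H$ has intensity $8b\le NK$, so Lemma 9 applies to it. Let $\Lambda$ be the union of the clusters of $H_1$ with at least $m$ vertices.

### Step 3: $\Lambda$ is thick

Fix $U$ with $|U|=k$. W.o.p. (7) holds and $|U\cap\omega|\ge pk/2$. Condition on such an $\omega$.

Explore the $H_1$-clusters of $U\cap\omega$, revealing the undiscovered neighbours of one vertex at each step. While fewer than $km$ vertices have been discovered, the number $\xi$ of new neighbours is a sum of independent indicators. By (7), its mean is at least $4-o(1)\ge3$. So
$$\mathbb E[e^{-\xi}\mid\text{past}]\le e^{-3(1-1/e)}\le e^{-3/2}.$$

If $\Lambda\cap U=\varnothing$, the exploration ends after $j$ steps for some $pk/2\le j<km$, having found at most $j$ new vertices. For a given $j$, this has probability at most $e^je^{-3j/2}$. The sum over $j$ is negligible, so $\Lambda$ is thick.

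For each vertex $v$, split $km$ vertices nearest to $v$ into $m$ groups of size $k$. W.o.p. all these groups meet $\Lambda$. Consequently, w.o.p.
$$\text{every ball of radius }km\text{ contains at least }m\text{ points of }\Lambda.\tag{8}$$

From now on, condition on $(\omega,H_1)$ such that (8) holds and (6) holds for $\Lambda$.

### Step 4: $\Lambda$ lies in one cluster of $H$

We claim that every partition $\Lambda=A\sqcup B$ with $|A|,|B|\ge m$ satisfies
$$b(A,B):=\sum_{x\in A,\,y\in B}b(x,y)\ge k^2/17.\tag{9}$$

Let $Q$ now be the transition matrix of the unstopped walk watched on $\Lambda$. Put
$$\alpha=(1-\varepsilon)^R,\qquad f=(1-\alpha)\sum_{s\ge0}\alpha^sQ^s1_A.$$
If the first $s$ gaps between visits to $\Lambda$ are all at most $R$, the walk stops at its $s$-th return with conditional probability at least $\varepsilon\alpha^s$. Let $\delta$ be the negligible bound in (6). For $x\in A$ we get
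$$K(x,B)\ge\varepsilon\sum_{s\ge0}\alpha^s\bigl(Q^s(x,B)-s\delta\bigr).$$
Since $\varepsilon\le1-\alpha\le R\varepsilon$, this is at least $(1-f(x))/R$ minus a negligible term. So, up to a negligible error,
$$b(A,B)\ge R^{-1}\langle1_A,1_A-f\rangle,$$
where the inner product on $\Lambda$ is weighted by degree.

Extend $f$ harmonically to $V$. The identity $(1-\alpha)(1_A-f)=\alpha(f-Qf)$ gives
$$\langle1_A,1_A-f\rangle=\|1_A-f\|^2+\frac\alpha{1-\alpha}\sum_{\{x,y\}\in E}(f(x)-f(y))^2.\tag{10}$$

Suppose that (10) is less than $m/16$. Since $\alpha/(1-\alpha)\ge k^{14}/2$, the sum over edges is at most $k^{-9}$. By Cauchy–Schwarz, $f$ then changes by at most $k^{-3/2}$ between vertices at distance at most $km$.

Also $\|1_A-f\|^2<m/16$ and $|A|,|B|\ge m$. So $f$ exceeds $3/4$ somewhere and is below $1/4$ somewhere. By connectedness, some vertex $v$ has $|f(v)-1/2|\le k^{-3/2}$. Then $1/4\le f\le3/4$ throughout the ball of radius $km$ around $v$. By (8), $\|1_A-f\|^2\ge m/16$, a contradiction. This proves (9).

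Now split $H_2$ into $r=\lceil\log_2n\rceil$ independent layers with intensity $4b/r$. Add their edges within $\Lambda$ to $H_1$, one layer at a time. Every component of $\Lambda$ has at least $m$ vertices. If there is more than one component, (9) shows that a given component receives no edge to the rest of $\Lambda$ with probability at most $\exp(-4k^2/(17r))$, which is negligible.

So w.o.p. each layer at least halves the number of components until only one remains. Hence w.o.p. $\Lambda$ lies in a single cluster of $H$.

### Step 5: Every vertex is visited

Fix $y$, and let $Z$ be the set of hubs whose scout hits $y$ before time $\tau$. Given $\omega$, take $H$ independent of the scouts.

Decomposing at the last visit to $y$ up to time $t$, and summing over $t<\tau$, gives
$$\tau\le g_\tau(y,y)\,E_y[\tau\wedge T_y^+].$$
By (5), $E_y[\tau\wedge T_y^+]\ge c\sqrt\tau$. Reversal and (6) now give
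$$\sum_{x\in\Lambda}\deg(x)P_x(T_y<\tau)=\deg(y)\,E_y\bigl|\{t<\tau\wedge T_y^+:X_t\in\Lambda\}\bigr|\ge\frac{c\sqrt\tau}R-2\ge\Delta k.$$
So $Z$ meets $\Lambda$ with probability at least $1-e^{-k}$.

Thus w.o.p. the clusters of $H$ that meet $Z$ contain $\Lambda$. By (6), w.o.p. the initial frog hits $\Lambda$ within $R$ steps. Now remove the conditioning on $H_1$ and apply Lemma 9 given $\omega$ and the scouts. It follows that w.o.p. the initial frog hits $\operatorname{In}(Z)$ within $R$ steps.

By Step 2, w.o.p. every arrow is traversed within time $\tau$. Therefore $y$ is visited w.o.p. A union bound over $y$ proves Theorem 4. ∎
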